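\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{{\mathfrak{h}}}
\newcommand{\hr}{{\mathfrak{h}_{\rm reg}}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eu}{{\rm eu}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}


\begin{document}

\pagestyle{plain}
\title{Unitarity of spherical rational Cherednik algebras
of complex reflection groups}
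\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $W$ be any finite complex reflection group, acting on a space $\h$.
We prove that the spherical rational Cherednik algebra of $W$ is unitary
as a bimodule over itself, for all Hermitian parameters in an explicit
convex region. The region is cut out by linear inequalities attached to
the parabolic subgroups of $W$, and contains all purely imaginary values
of the centered parameter. Thus these quantizations of the cone
$(\h\oplus\h^*)/W$ are given by positive short star-products in the sense
of Beem, Peelaers and Rastelli \cite{BPR} and of Etingof and Stryker
\cite{ES}. For $W$ of order two, this is the unitarity of the spherical
principal and complementary series of $SL_2(\C)$. For cyclic $W$ it
follows from the work of Etingof, Klyuev, Rains and Stryker \cite{EKRS}.
We also identify the resulting Hilbert space with $L^2(\h)^W$, and deduce
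a Plancherel theorem for the Calogero--Moser system of $W$ over the field
of complex numbers.

Our starting point is Etingof's paper \cite{E}. There the contravariant
form of a real reflection group is studied through an integral of
Macdonald--Mehta type over $\h_\R$, which is analyzed near each stratum in
terms of its stabilizer. A complex reflection group has no $\h_\R$, so we
integrate over $\h$ itself. The Macdonald--Mehta weight is then replaced
by $|\psi|^2$, where $\psi$ is an analog for $W$ of the Bessel function
$K_\nu$.

Section 2 fixes the notation and proves the algebraic facts that we need.
The unitarity theorem is stated and proved in Section 3. The Plancherel
theorem is derived from it in Section 4.

\section{Preliminaries}

\subsection{Complex reflection groups}

Let $\h$ be a complex vector space of dimension $r$ with a Hermitian inner
product $(,)$, linear in the first argument, and let $W\ne 1$ be a finite
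group of unitary transformations of $\h$ generated by reflections. We
write $\la\xi,x\ra$ for the pairing of $\xi\in\h^*$ with $x\in\h$. For
$v\in\h$ we put $\bar v=(\cdot,v)\in\h^*$.

Let $\hr$ be the complement of the reflection hyperplanes. Stabilizers of
points of $\h$ are called {\it parabolic subgroups}. By Steinberg's
theorem they are generated by reflections. For a parabolic subgroup $W'$,
we denote by $\h'$ the orthogonal complement of $\h^{W'}$.

For a reflection hyperplane $H$, choose $\alpha_H\in\h^*$ with kernel $H$,
and a nonzero vector $\alpha_H^\vee\perp H$. Let $W_H$ be the pointwise
stabilizer of $H$, let $n_H=|W_H|$, and put
$$
e_{H,j}=\frac{1}{n_H}\sum_{w\in W_H}\det(w)^{-j}w,\qquad 0\le j<n_H .
$$
This idempotent fixes the function $\alpha_H^{-j}$.

A {\it parameter} is a collection of complex numbers $k=(k_{H,j})$,
constant on $W$-orbits of hyperplanes, with $\sum_jk_{H,j}=0$. Define
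elements $z_H$ and numbers $\kappa_s$ by
$$
z_H=\sum_jk_{H,j}e_{H,j}=\sum_{s\in W_H,\ s\ne 1}\kappa_s s .
$$
The {\it centered parameter} is $\mu_{H,j}=k_{H,j}+j-(n_H-1)/2$. Let
$\Sigma$ be the product of the symmetric groups $S_{n_H}$ over the orbits
of hyperplanes. It acts on parameters by permuting the numbers
$\mu_{H,j}$ for each $H$. Put $k^*_{H,j}=-k_{H,n_H-1-j}$. The centered
parameter of $k^*$ is a permutation of $-\mu$.

\begin{definition}
The parameter $k$ is {\it Hermitian} if $\bar k\in\Sigma k^*$, i.e., if
each multiset $\{\mu_{H,j}\}_j$ is stable under $\mu\mapsto-\bar\mu$.
\end{definition}

Let $E$ be an irreducible representation of a parabolic subgroup $W'$. Let
$m(E)$ be the least $m$ such that $(\C[\h']_m\otimes E)^{W'}\ne0$. Let
$z(E)$ be the scalar by which the central element
$\sum_{W_H\subset W'}z_H$ acts on $E$. It is a linear function of $k$ with
rational coefficients. Put
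$$
\omega(W',k)=\min_E\ \re\big(m(E)+z(E)\big).
$$

\begin{definition}
We denote by $\cP$ the set of parameters $k$ such that
$$
\omega(W',k)+\tfrac12\dim\h'>0
$$
for every parabolic subgroup $W'\ne 1$.
\end{definition}

The number $m(E)+z(E)+\frac12\dim\h'$ is the lowest weight of the
symmetrized Euler element on the spherical part of the standard module
attached to $E$. So $\cP$ is defined by a condition of positive energy.

\subsection{Cherednik algebras}

We recall some standard facts from \cite{EG,DO}. Let $\cD$ be the algebra
of algebraic differential operators on $\hr$. The Dunkl operators
$$
D_y=\partial_y-\sum_H\frac{\alpha_H(y)}{\alpha_H}z_H\in\cD\rtimes W,
\qquad y\in\h,
$$
commute, and $wD_yw^{-1}=D_{wy}$. Together with $W$ and $\C[\h]$ they
generate the rational Cherednik algebra $\cH_k$, whose remaining defining
relation is
\begin{equation}\label{rel}
[D_y,\eta]=\la\eta,y\ra-\sum_s\kappa_s\la s\eta-\eta,y\ra s,
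\qquad \eta\in\h^* .
\end{equation}
The map $p\otimes w\otimes q\mapsto p\,w\,q(D)$ is an isomorphism
$\C[\h]\otimes\C W\otimes\C[\h^*]\to\cH_k$. All this remains true when the
coordinates of $k$ are indeterminates.

Let $\e=|W|^{-1}\sum_ww$. We identify the {\it spherical subalgebra}
$\e\cH_k\e$ with
$$
U_k=\{a\in\cD^W\mid a\e\in\cH_k\}.
$$
It contains $\C[\h]^W$, the Euler field $\eu$, and the
{\it Calogero--Moser operators} $L_q$, $q\in\C[\h^*]^W$, defined by
$L_q\e=q(D)\e$. It is graded by the degree of homogeneity, and the
principal symbols of its elements span $A=\C[\h\oplus\h^*]^W$. Let
$F_n\subset U_k$ be spanned by the homogeneous operators whose principal
symbol has total degree at most $n$. This is the filtration in which
$\eta$ and $D_y$ have degree one, and ${\rm gr}\,U_k=A$. Let $\iota$ be
the automorphism of $U_k$ induced by $x\mapsto-x$. It acts on $A_n$ by
$(-1)^n$.

Let $D'_\eta$, $\cH'_k$ and $U'_k$ be the same objects for the action of
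$W$ on $\h^*$, so that $\kappa'_s=\kappa_{s^{-1}}$. Replacing $E$ by
$E^*$, we see that $\omega(W',k)$ is the same for $\h$ and $\h^*$. We let
$U_k$ act on smooth functions of $v\in\hr$ by holomorphic derivatives. We
let $U'_k$ act on them through the variable $\xi=\bar v$, i.e., by
antiholomorphic derivatives. The two actions commute.

We will use three filtered maps between these algebras.

(a) {\it Transposition} $a\mapsto a^t$ is the anti-automorphism of
$\cD\rtimes W$ which fixes functions and sends $\partial_y$ to
$-\partial_y$ and $w$ to $w^{-1}$. Since
$\alpha_He_{H,j}^t\alpha_H^{-1}=e_{H,n_H-1-j}$, it sends $D_y(k)$ to
$-D_y(k^*)$. Hence $U_k^t=U_{k^*}$.

(b) {\it Complex conjugation} of operators,
$\bar af=\overline{a\bar f}$, is an antilinear isomorphism
$U_k\to U'_{\bar k}$.

(c) By (\ref{rel}), the formulas $\phi(\eta)=-D'_\eta$, $\phi(D_y)=-y$,
$\phi(w)=w^{-1}$ define an anti-isomorphism $\phi:\cH_k\to\cH'_k$. It
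induces an anti-isomorphism $\phi:U_k\to U'_k$.

The next lemma is a concrete form of a known symmetry, cf.\ \cite{BC,Lo}.
We need it as an equality of differential operators, so we include a proof.

\begin{lemma}\label{sym}
The subalgebra $U_k\subset\cD$ and the operators $L_q$ depend only on the
$\Sigma$-orbit of $k$.
\end{lemma}

\begin{proof}
Each $F_n$ has a basis depending polynomially on $k$, so it is enough to
treat generic $k$. Near a generic point of a hyperplane $H$, use the
coordinate $\alpha=\alpha_H$ and $W_H$-invariant coordinates $t$ along
$H$. Put $n=n_H$ and $\lambda_j=k_{H,j}+j$. We claim that $a\in\cD^W$
belongs to $U_k$ if and only if it preserves the spaces of germs
$\alpha^{\lambda_j}\C\{\alpha^n,t\}$ for all $H$ and $j$. This condition
is $\Sigma$-invariant.

Let $W_H$ act on $S=\alpha^{k_{H,j}}\C\{\alpha,t\}$ so that
$\alpha^{\lambda_j}$ is invariant. Then $z_H$ multiplies
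$\alpha^{k_{H,j}}$ by $k_{H,j}$, so
$\partial_y-\alpha(y)\alpha^{-1}z_H$ preserves $S$. Hence $\cH_k$
preserves the subspace $\C W\otimes_{\C W_H}S$ of the $\cD\rtimes W$-module
$\C W\otimes_{\C W_H}S[\alpha^{-1}]$. Taking $W$-invariants, we get the
``only if'' part.

Conversely, suppose $a$ preserves these spaces. Write
$a=\sum_l\alpha^{nl}a_l(\theta,t,\partial_t)$, where
$\theta=\alpha\partial_\alpha$. For $l<0$, the operator $a_l$ vanishes at
the $n|l|$ distinct values $\theta=\lambda_j+ni$, $0\le i<|l|$. So it is
divisible by a polynomial in $\theta$ of degree $n|l|$. The symbol of
$\theta$ is divisible by $\alpha$, so the principal symbol of $a$ has no
pole along $H$. Hence this symbol lies in $A$. Subtracting an element of
$U_k$ with the same symbol, we get $a\in U_k$ by induction on the order.

Finally, let $q$ be homogeneous of degree $d$. A nonzero element of $U_k$
of degree $-d$ has order at least $d$. Therefore $L_q$ is the only element
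of $U_k$ of degree $-d$ with principal symbol $q$.
\end{proof}

\subsection{Local exponents}

Let $\mathcal R=\C[\h]^W\otimes\C[\h^*]^W$, regarded as a ring of
functions of $(x,\xi)$. We let it act on $U_k$ by
$(p\otimes q)\cdot a=p\,a\,L_{q^-}$, where $q^-(\xi)=q(-\xi)$. By
Chevalley's theorem, $A$ is a free $\mathcal R$-module of rank $|W|$.
Choose a bihomogeneous basis of $A$ starting with $1$, and lift it to
homogeneous elements $u_1=1,u_2,\dots,u_{|W|}\in U_k$, polynomial in $k$.
They form an $\mathcal R$-basis of $U_k$.

Let $v_0\in\h$ have stabilizer $W'$. Let $\Omega_0$ be a small ball
centered at $v_0$, and $\Omega=W\Omega_0$. Let $\vartheta$ be the
$W$-invariant holomorphic vector field on $\Omega$ which coincides on
$\Omega_0$ with the Euler field of the summand $\h'$ of
$\h=\h^{W'}\oplus\h'$.

\begin{lemma}\label{loc}
One has $\vartheta u_i=\sum_jB_{ij}\cdot u_j$, where $B(x,\xi)$ is
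holomorphic in $x\in\Omega$, polynomial in $\xi$ and $k$, and
$W$-invariant in each of $x$ and $\xi$. For any $\xi$, all eigenvalues of
$B(v_0,\xi)$ have real part at least $\omega(W',k)$. If $v_0=0$ and
$\xi=0$, this bound is attained.
\end{lemma}

\begin{proof}
Let $N=\cO(\Omega)\cH_k\e\cong\cO(\Omega)\otimes\C[\h^*]$. This space is
stable under left multiplication by $W$. It is also stable under $D_y$,
because $[D_y,g]\in\cO(\Omega)\rtimes W$ for $g\in\cO(\Omega)$. If
$\vartheta=\sum_ig_i\partial_{y_i}$, then
\begin{equation}\label{theta}
\vartheta=\sum_ig_iD_{y_i}+\sum_H\frac{\vartheta(\alpha_H)}{\alpha_H}z_H .
\end{equation}
The $g_i$ vanish at $v_0$. On $\Omega_0$, the function
$\vartheta(\alpha_H)/\alpha_H$ equals $1$ if $v_0\in H$, and otherwise it
is holomorphic and vanishes at $v_0$. So $\vartheta$ preserves $N$, and
hence its invariants $N^W=\cO(\Omega)^W\otimes_{\C[\h]^W}U_k\e$. This
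gives the matrix $B$. The same argument works for indeterminate $k$.

Now specialize the right action of $\C[\h^*]^W$ on $N$ at $-\xi$. We get a
$W$-equivariant vector bundle on $\Omega$. Let $V$ be its fiber at $v_0$.
By (\ref{theta}), $\vartheta$ acts on $V$ as $\sum_{H\ni v_0}z_H$. Let
$\mathfrak m\subset\cO(\Omega)^W$ be the ideal of $v_0$. The matrix
$B(v_0,\xi)$ represents the action of $\vartheta$ on the specialization of
$(N/\mathfrak mN)^W$. Filter this space by the order of vanishing at
$v_0$. The associated graded space is $\bigoplus_m(C_m\otimes V)^{W'}$,
where $C$ is the quotient of $\C[\h']$ by the $W'$-invariants of positive
degree. If $E\subset V$ is irreducible, then $\vartheta$ acts on
$(C_m\otimes E)^{W'}$ by $m+z(E)$, and the first nonzero such space has
$m=m(E)$. This gives the bound. If $v_0=\xi=0$, then $V$ is the
coinvariant algebra of $\h^*$, which contains every $E$.
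\end{proof}

\begin{corollary}\label{region}
The set $\cP$ is open, convex and $\Sigma$-invariant, and membership in it
depends only on $\re k$. It contains every $k$ such that $\re k$ lies in
the convex hull of the $\Sigma$-orbit of $k=0$. In particular, it contains
every $k$ with purely imaginary $\mu$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{loc} to $(W',\h')$ with $v_0=\xi=0$. It expresses
$\omega(W',k)$ in terms of the spherical algebra of $W'$, its Euler field
and its Calogero--Moser operators. So $\omega(W',k)$ is $\Sigma$-invariant
by Lemma \ref{sym}. The set $\cP$ is given by finitely many strict linear
inequalities on $\re k$, which hold at $k=0$. The barycenter of a
$\Sigma$-orbit is $\mu=0$.
\end{proof}

We will also use the global version of Lemma \ref{loc},
\begin{equation}\label{glob}
\eu\,u_i=\sum_jG_{ij}\cdot u_j,\qquad G_{ij}\in\mathcal R .
\end{equation}
Let $(p_i,q_i)$ be the bidegree of the symbol of $u_i$. Then $G_{ij}$ is a
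sum of terms of bidegree $(p_i-p_j+1-l,\ q_i-q_j+1-l)$ with $l\ge0$. The
terms with $l=0$ form a matrix $G^0$, which describes multiplication by
the symbol of $\eu$ on $A$. Computing at a generic point, we find
\begin{equation}\label{charpol}
\det\big(\lambda-G^0(x,\xi)\big)=\prod_{w\in W}\big(\lambda+\la w\xi,x\ra\big).
\end{equation}

\subsection{Positive traces}

The algebra $\C[\h\oplus\h^*]$ is generated by $y\in\h$ and
$\bar y\in\h^*$. Let $\rho_0$ be its antilinear automorphism with
$\rho_0(y)=\bar y$ and $\rho_0(\bar y)=-y$. It preserves $A$, and is the
conjugation defined by the hyperk\"ahler structure of the cone.

\begin{definition}(\cite{ES,EKRS})
A {\it positive trace} on $U_k$ consists of a filtered antilinear
automorphism $\rho$ with ${\rm gr}\,\rho=\rho_0$ and $\rho^2=\iota$, and a
linear functional $T$, such that
$$
T(ab)=T(b\,\iota(a)),\qquad T(a\rho(a))>0\ \text{ for }a\ne0 .
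$$
\end{definition}

Under the inner product $T(a\rho(b))$, the adjoint of left multiplication
by $a$ is right multiplication by $\rho(a)$. For a central reduction of an
enveloping algebra, this is the usual unitarity condition on a spherical
representation of the complex group.

\section{The main theorem}

\subsection{Statement of the theorem}

In \S\ref{secpsi} we attach to every parameter $k$ a $W$-invariant real
analytic function $\psi=\psi_k$ on $\hr$. It satisfies
$L_q\psi=q(-\bar v)\psi$, and is asymptotic to $e^{-|v|^2}$ along every
ray in $\hr$. Let $dv$ be the Lebesgue measure on $\h$.

\begin{theorem}\label{main}
Let $W$ be a finite complex reflection group, and let $k\in\cP$ be
Hermitian. Then $a\psi\in L^2(\h)$ for all $a\in U_k$, and $U_k$ has a
positive trace $(\rho,T)$ given by
$$
T(a\rho(b))=\int_\h (a\psi)(v)\,\overline{(b\psi)(v)}\,dv .
$$
In particular, $U_k$ has a positive trace whenever $\mu$ is purely
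imaginary.
\end{theorem}

\begin{corollary}\label{star}
For $k$ as in the theorem, $U_k$ can be identified with $A$ so that the
product of $a\in A_m$ and $b\in A_n$ has the form
$$
a*b=\sum_{j=0}^{\min(m,n)}C_j(a,b),\qquad C_j(a,b)\in A_{m+n-2j},
$$
and the constant term of $a*\rho_0(a)$ is positive for $a\ne0$. If
moreover $k^*\in\Sigma k$, for instance if $\mu=0$, then
$C_j(a,b)=(-1)^jC_j(b,a)$.
\end{corollary}

These are the truncation, positivity and evenness conditions of
\cite{BPR}.

Now let $W$ be an irreducible finite Coxeter group with Coxeter number
$h$, and let $c$ be a constant parameter in the normalization of \cite{E}.
Then $k_{H,0}=-c$, $k_{H,1}=c$ and $\kappa_s=-c$. This parameter is
Hermitian exactly when $c\in\R$ or $\re c=-1/2$.

\begin{corollary}\label{cox}
If $c$ is Hermitian, then $\psi\in L^2(\h)$ if and only if
$$
-1-1/h<\re c<1/h .
$$
In this range the spherical Cherednik algebra has a positive trace.
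\end{corollary}

By \cite{E}, $c=1/h$ is the first positive value at which the irreducible
spherical representation does not have full support. There it is
one-dimensional. So our complementary series ends at a one-dimensional
representation, as it does for $SL_2(\C)$.

\begin{example}
Let $W=\{\pm1\}$, $\h=\C$, and $\nu=c+1/2$. Then $U_k$ is a central
reduction of $U(\mathfrak{sl}_2)$, and
$$
\psi(v)=\sqrt{2/\pi}\ |v|\,K_\nu(|v|^2),\qquad
T(1)=\frac{\pi\nu}{\sin\pi\nu}.
$$
The theorem applies to $\nu\in i\R$ and to $-1<\nu<1$.
\end{example}

\begin{remark}
For $k=0$, Corollary \ref{star} gives the Moyal product. Short
star-products on quotient singularities for generic parameters, without
positivity, are constructed in \cite{ES}. Positive traces for cyclic
groups are studied in \cite{Kl} and classified in \cite{EKRS}. For
$W=G(\ell,1,n)$ the algebra $U_k$ is a quantized Coulomb branch \cite{KN},
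and for imaginary $\mu$ gauge theory provides integral formulas for a
positive trace, see \cite{DPY,GO,Ga}. No such description is available for
general $W$. The idea of representing a trace by a vector on which
holomorphic and antiholomorphic operators agree is taken from Gaiotto
\cite{Ga}. The methods of \cite{E} were extended in other directions by
Griffeth and Juteau \cite{GJ} and by Shelley-Abrahamson \cite{SA}.
\end{remark}

\begin{remark}
We do not classify all positive traces on $U_k$, and we do not claim that
there are none for $k\notin\cP$. The sharpness in Corollary \ref{cox}
refers to the convergence of the integral.
\end{remark}

\subsection{Proof of Theorem \ref{main}}

\subsubsection{Decaying solutions of linear systems}

We need the following standard fact, with uniform constants.

\begin{lemma}\label{ode}
Let $B$ be a matrix with no eigenvalue of real part $-\gamma$, and with
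$d$ eigenvalues of real part less than $-\gamma$. There exist
$\varepsilon,C>0$ with the following property. If
$\|B(t)-B\|\le\varepsilon$ for $t\ge t_0$, then the solutions of
$g'=B(t)g$ with $e^{\gamma t}g(t)\to0$ as $t\to\infty$ form a space of
dimension at most $d$, and they satisfy
$|g(t)|\le Ce^{-\gamma(t-t_0)}|g(t_0)|$ for $t\ge t_0$.
\end{lemma}

\begin{proof}
We may assume $\gamma=0$. The Jordan form gives a nondegenerate Hermitian
form $Q$ with $d$ negative squares such that $\re Q(Bg,g)\ge|g|^2$. For
small $\varepsilon$ we have $Q(g,g)'\ge|g|^2$. So a solution tending to
zero satisfies $\int_{t_0}^\infty|g|^2\le-Q(g(t_0),g(t_0))$. This bounds
the dimension. The estimate follows since $|(|g|^2)'|\le C|g|^2$.
\end{proof}

\subsubsection{The Bessel system}

Consider the following system for a vector function
$\Phi=(\Phi_w)_{w\in W}$ of regular $x\in\h$ and regular $\xi\in\h^*$:
\begin{equation}\label{sys}
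d\Phi_w=-\Phi_w\,d\la w\xi,x\ra
+\sum_s\kappa_s\Phi_{sw}\,d\log\la sw\xi-w\xi,x\ra .
\end{equation}
For fixed $\xi$ this is the usual first order form of the eigenvalue
problem for Dunkl operators \cite{Op}. The equations in $\xi$ are analogous
to the dynamical equations of \cite{FMTV}.

The system is integrable. Indeed, write it as $d\Phi=(d\Lambda+\Theta)\Phi$,
where $\Lambda$ is diagonal and $\Theta$ is closed. The entry of $\Theta$
in position $(w,sw)$ is proportional to $d(\Lambda_w-\Lambda_{sw})$, so
$d\Lambda\wedge\Theta+\Theta\wedge d\Lambda=0$. For $s\in W_H$, the
function $\la sw\xi-w\xi,x\ra$ is a constant multiple of
$\alpha_H(x)\alpha^\vee_{w^{-1}H}(\xi)$. Hence $\Theta$ is the sum of
$\sum_Hz_H\,d\log\alpha_H$, acting on the index $w$ from the left, and
$\sum_Hz_H\,d\log\alpha_H^\vee$, acting on it from the right. Each of
these forms has square zero, by the flatness of the KZ connection
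\cite{BMR}. The two actions commute, so $\Theta\wedge\Theta=0$.

For a local solution $\Phi$, put $K=\sum_w\Phi_w$. For
$b=\sum_wb_ww\in\cD\rtimes W$, put $\Phi(b)=\sum_wb_w\Phi_w$, where the
$b_w$ act in $x$. The equations (\ref{sys}) in the variable $x$ say that
$\Phi(wD_y)=-\la\xi,y\ra\Phi_w$. Therefore
\begin{equation}\label{pbw}
\Phi(b\,q(D))=q(-\xi)\Phi(b),\qquad
\Phi(p\,w\,q(D))=p(x)q(-\xi)\Phi_w .
\end{equation}

\begin{lemma}\label{bisp}
For $a\in U_k$ and $P\in\mathcal R$, one has
$$
(P\cdot a)K=P(x,\xi)\,aK,\qquad aK=\phi(a)K,
$$
where $\phi(a)$ acts in $\xi$.
\end{lemma}

\begin{proof}
We have $aK=|W|\Phi(a\e)$, so the first formula follows from (\ref{pbw}).
The functions $\Phi'_w=\Phi_{w^{-1}}$ satisfy the system (\ref{sys}) for
$\h^*$, in which $x$ and $\xi$ exchange roles. By (\ref{pbw}) and its
analog for $\h^*$, we have $\Phi'(\phi(b))=\Phi(b)$ for $b=p\,w\,q(D)$,
hence for all $b\in\cH_k$. Take $b=a\e$.
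\end{proof}

\subsubsection{The function $\psi$}\label{secpsi}

Put
$$
\beta(x,\xi)=\min_{w\ne1}\ \re\la\xi-w\xi,x\ra .
$$
If $\beta>0$, then $x$ and $\xi$ are regular. Let $Z$ be the operator
$(Z\Phi)_w=\sum_s\kappa_s\Phi_{sw}$, and let $\delta$ be the vector with
components $\delta_{w,1}$. We study (\ref{sys}) along rays, as was done
for the Dunkl kernel in \cite{RdJ}.

\begin{proposition}\label{sol}
On the set $\beta>0$ there is a unique solution $\Phi$ of (\ref{sys}) such
that $\Psi:=e^{\la\xi,x\ra}\Phi$ tends to $\delta$ as $\beta\to\infty$. It
is entire in $k$, and
\begin{equation}\label{crude}
|\Psi|\le C(1+\beta^{-1})^{\|Z\|},
\end{equation}
where $C$ depends only on $W$ and $k$.
\end{proposition}

\begin{proof}
Along the ray $(tx,\xi)$, $t>0$, the system reads
\begin{equation}\label{ray}
\Psi_w'=b_w\Psi_w+t^{-1}(Z\Psi)_w,\qquad b_w=\la\xi-w\xi,x\ra .
\end{equation}
Here $b_1=0$ and $\re b_w\ge\beta$ for $w\ne1$. By Lemma \ref{ode}, the
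solutions of (\ref{ray}) of polynomial growth form a space of dimension at
most one. This gives uniqueness.

For existence, consider the integral equation
\begin{equation}\label{inteq}
\Psi_w(t)=\delta_{w,1}-\int_t^\infty e^{b_w(t-u)}(Z\Psi)_w(u)\frac{du}{u},
\qquad t\ge t_0 .
\end{equation}
Use the norm
$\sup_{t\ge t_0}\big(|\Psi_1(t)|+\sqrt{\beta t}\,\max_{w\ne1}|\Psi_w(t)|\big)$.
Since $(Z\Psi)_1$ does not involve $\Psi_1$, the integral operator has
norm $O((\beta t_0)^{-1/2})$ for $\beta t_0\ge1$. So there is a constant
$C_0$, locally bounded in $k$, such that (\ref{inteq}) can be solved by
iteration when $\beta t_0\ge C_0$. The solution satisfies
$\Psi(t_0)=\delta+O((\beta t_0)^{-1/2})$ and is holomorphic in
$(x,\xi,k)$. Extend it to all $t>0$ by (\ref{ray}), and let $\Psi(x,\xi)$
be its value at $t=1$. Since $\re b_w\ge0$, we have
$|\Psi|'\ge-\|Z\|\,|\Psi|/t$. Integrating from $1$ to
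$\max(1,C_0/\beta)$, we get (\ref{crude}).

It remains to check the whole system. Let
$\nabla=d-d\Lambda-\Theta$. By uniqueness, the value of our solution at
time $t$ is $\Psi(tx,\xi)$, so $\nabla_{\eu}\Phi=0$. Let $Y$ be one of the
vector fields $x_i\partial/\partial x_j$ and $\partial/\partial\xi_j$.
They commute with $\eu$ and span the tangent space. By flatness,
$e^{\la\xi,x\ra}\nabla_Y\Phi$ solves (\ref{ray}). It has polynomial growth
by Cauchy's estimates, so it is a multiple of $\Psi$ on each ray. Its
component with $w=1$ is
$$
Y\Psi_1-\sum_s\kappa_s\Psi_s\,Y\log\la s\xi-\xi,x\ra ,
$$
which tends to zero along the ray. Hence $\nabla_Y\Phi=0$.
\end{proof}

From now on, $\Phi$ and $K$ refer to this solution and its analytic
continuations. For $v\in\hr$ we have
\begin{equation}\label{dist}
\beta(v,\bar v)=\tfrac12\min_{w\ne1}|v-wv|^2
\ge{\rm const}\cdot\min_H|\alpha_H(v)|^2>0,
\end{equation}
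because the fixed space of any $w\ne1$ lies in a reflection hyperplane.
So we can define
$$
\psi_k(v)=K(v,\bar v),\qquad M_k=U_k\psi_k .
$$
By uniqueness, $K$ is invariant under $(x,\xi)\mapsto(wx,w\xi)$ and under
$(x,\xi)\mapsto(\lambda x,\lambda^{-1}\xi)$, $\lambda\in\C^\times$. Hence
$\psi_k$ is invariant under $W$ and under the unit circle. By Lemma
\ref{bisp}, $a\psi_k=\phi(a)\psi_k$. So $M_k=U'_k\psi_k$, and $M_k$ is
stable under both $U_k$ and $U'_k$.

Let $f$ be the vector with components $f_i=u_iK$. Let $\theta\in\hr$ be a
unit vector, and put $g_i(t)=t^{-p_i}f_i(t\theta,\bar\theta)$. By
(\ref{glob}) and Lemma \ref{bisp},
\begin{equation}\label{infty}
g'=\big(G^0(\theta,\bar\theta)+O(1/t)\big)g\qquad(t\ge1),
\end{equation}
uniformly in $\theta$ and locally uniformly in $k$. By (\ref{pbw}) and
(\ref{crude}), $e^{\gamma t}g(t)\to0$ for every $\gamma<1$.

\begin{proposition}\label{props}
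(i) $\psi_k$ depends only on the $\Sigma$-orbit of $k$.

(ii) $\overline{\psi_k}=\psi_{\bar k}$ and $\overline{M_k}=M_{\bar k}$.

(iii) If $a\in U_k$ and $a\psi_k=0$, then $a=0$.
\end{proposition}

\begin{proof}
(i) By Lemma \ref{sym}, we can use the same $u_i$, and hence the same
equation (\ref{infty}), for all parameters in one orbit. By
(\ref{charpol}), $-1$ is a simple eigenvalue of $G^0(\theta,\bar\theta)$,
and the other eigenvalues have larger real part. Lemma \ref{ode}, with
$\gamma$ slightly less than $1$, shows that the vectors $g$ for two such
parameters are proportional. Their first components $K(t\theta,\bar\theta)$
are both asymptotic to $e^{-t}$, so they are equal. Finally,
$K(t\theta,\bar\theta)=\psi(\sqrt t\,\theta)$.

(ii) We have $\overline{\kappa_s(k)}=\kappa_{s^{-1}}(\bar k)$. So the
complex conjugate of (\ref{sys}) is the system for $\h^*$ with parameter
$\bar k$. By the symmetry used in Lemma \ref{bisp} and by uniqueness,
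$\overline{K_k(x,\xi)}=K_{\bar k}(\bar\xi,\bar x)$. This gives the first
equality. Then $\overline{M_k}=U'_{\bar k}\psi_{\bar k}=M_{\bar k}$.

(iii) Let $a\in F_n$ have nonzero image $\sigma\in A_n$. By (\ref{pbw})
and Proposition \ref{sol},
$$
(a\psi)(tv)=t^ne^{-t^2|v|^2}\big(\sigma(v,-\bar v)+o(1)\big),
\qquad t\to+\infty .
$$
The points $(v,-\bar v)$, $v\in\hr$, are Zariski dense in
$\h\oplus\h^*$, so $a\psi\ne0$.
\end{proof}

\subsubsection{Square integrability}

As in the theory of matrix coefficients \cite{CM}, the behavior of the
functions in $M_k$ near a stratum is controlled by the local exponents.

\begin{proposition}\label{l2}
Let $\gamma<1$ and $a\in U_k$. For $k\in\cP$, the function
$e^{\gamma|v|^2}a\psi_k$ belongs to $L^2(\h)$. If $a$ depends polynomially
on $k$, its norm is locally bounded on $\cP$.
\end{proposition}

\begin{proof}
By Lemma \ref{bisp}, it suffices to treat the vector $f(v):=f(v,\bar v)$.
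All the constants below are uniform for $k$ near a given $k_0\in\cP$.

We first show that $f$ is square integrable near each point $v_0$. Let
$W'$ be the stabilizer of $v_0$. We use induction on $\dim\h'$, the case
$W'=1$ being clear. Put $\omega=\omega(W',k_0)$, and choose
$\varepsilon>0$ with $\omega-\varepsilon+\frac12\dim\h'>0$. By Lemmas
\ref{loc} and \ref{bisp}, $\vartheta f=Bf$, and there is a Hermitian norm
in which $\re(Bg,g)\ge(\omega-\varepsilon)|g|^2$ for $(x,\xi,k)$ near
$(v_0,\bar v_0,k_0)$. Write $x=x_0+x'$ with $x_0\in\h^{W'}$ and
$x'\in\h'$. Integrating along $\vartheta$, we get
$$
|f(x_0+tx',\xi)|\le Ct^{\omega-\varepsilon}|f(x_0+x',\xi)|,
\qquad 0<t\le1 .
$$
We also have $f_i=\phi(u_i)K$, and the $\phi(u_i)$ form a basis of $U'_k$
of the same kind. So the same estimate holds in the variable $\xi$. Both
estimates are valid for every branch of $f$. Continue $f$ analytically to
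the points $(x_0+t_1x',\bar x_0+t_2\bar x')$, $0<t_1,t_2\le1$, and apply
them in turn. This gives
$$
|f(x_0+tx')|\le Ct^{2\omega-2\varepsilon}|f(x_0+x')| .
$$
Let $Y$ be the shell $|x_0-v_0|\le\tau$, $\tau/2\le|x'|\le\tau$, where
$\tau$ is small. It is compact, and its points have stabilizers of smaller
rank, so $\int_Y|f|^2<\infty$. The integral of $|f|^2$ over the set
$|x_0-v_0|\le\tau$, $|x'|\le\tau$ is therefore at most
$$
C\sum_{j\ge0}2^{-j(4\omega-4\varepsilon+2\dim\h')}\int_Y|f|^2<\infty .
$$

Now we estimate $f$ at infinity. Let $\theta_0$ be any unit vector, regular
or not. Choose $\gamma'\in(\gamma,1)$ so that $G^0(\theta_0,\bar\theta_0)$
has no eigenvalue of real part $-\gamma'$. Applying Lemma \ref{ode} to
(\ref{infty}), we get $|g(t)|\le Ce^{-\gamma't}|g(1)|$ for $t\ge1$ and all
regular $\theta$ near $\theta_0$. By (\ref{infty}), the norms $|g(t)|$ for
$1\le t\le4$ are uniformly comparable. By homogeneity,
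$f_i(R\theta)=R^{p_i+q_i}g_i(R^2)$. Since the sphere is compact, there is
$\gamma''>\gamma$ such that
$$
|f(R\theta)|\le Ce^{-\gamma''R^2}|f(R'\theta)|
\qquad(R\ge1,\ 1\le R'\le2)
$$
for all regular unit vectors $\theta$. Together with local square
integrability, this proves the proposition.
\end{proof}

\subsubsection{Integration by parts}

The operators in $U_k$ and the functions in $M_k$ are singular on the
reflection hyperplanes. The next proposition says that this produces no
boundary terms.

\begin{proposition}\label{parts}
Suppose that $k,k^*\in\cP$. Then
$$
\int_\h(af)\,g\,dv=\int_\h f\,(a^tg)\,dv
$$
for all $a\in U_k$, $f\in M_k$ and $g\in M_{k^*}$.
\end{proposition}

\begin{proof}
Write $f=a_1\psi_k$ and $g=a_2\psi_{k^*}$, and include $a,a_1,a_2$ in
families depending polynomially on $k$. By Proposition \ref{l2} and
Cauchy's formula, both sides are holomorphic on
$\{k\mid k,k^*\in\cP\}$. This is a convex open set containing $0$. So we
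may assume that $k$ is small.

Let $\Phi^*$ be the solution of Proposition \ref{sol} for $k^*$. For
$b,b'\in\cD\rtimes W$, define a function on $\hr$ by
$$
Q(b,b')=\sum_{w\in W}\Phi(wb)\,\Phi^*(wb')\Big|_{(x,\xi)=(v,\bar v)} .
$$
If $u$ is a function or an element of $W$, then $Q(ub,b')=Q(b,u^tb')$.
Hence
\begin{equation}\label{div}
Q(D_yb,b')-Q(b,D_y^tb')=\sum_w\partial_{wy}\big(\Phi(wb)\Phi^*(wb')\big).
\end{equation}

Now let $b\in\cH_k$, $b'\in\cH_{k^*}$, and
$J(v)=1+\sum_H|\alpha_H(v)|^{-1}$. Since $k$ is small, (\ref{pbw}),
(\ref{crude}) and (\ref{dist}) show that $\Phi(wb)\Phi^*(wb')$ is
$O(J^{1/2}e^{-|v|^2})$. By the formula for $D_y$, its first holomorphic
derivatives are $O(J^{3/2}e^{-|v|^2})$. The last function is integrable,
because the hyperplanes have real codimension two.

Let $\chi$ be a smooth function equal to $0$ on $[0,1]$ and to $1$ on
$[2,\infty)$. The cutoffs $\prod_H\chi(|\alpha_H|/\varepsilon)$ have
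gradient $O(J)$ uniformly in $\varepsilon$, and this gradient tends to
zero pointwise as $\varepsilon\to0$. By dominated convergence, the right
side of (\ref{div}) has integral zero. Hence
$\int Q(ub,b')=\int Q(b,u^tb')$ for all $u\in\cH_k$. It remains to take
$u=a\e$, $b=a_1\e$ and $b'=a_2\e$.
\end{proof}

\subsubsection{Proof of Theorem \ref{main}}

Let $k\in\cP$ be Hermitian. By Corollary \ref{region}, $k^*\in\cP$. By
Lemma \ref{sym} and Proposition \ref{props},
$\overline{\psi_k}=\psi_{k^*}$ and $\overline{M_k}=M_{k^*}$. For
$a\in U_k$, put $a^\dagger=\overline{a^t}$. By Lemma \ref{sym} for $\h^*$,
this operator lies in $U'_k$. Write $\la\,,\ra$ for the inner product of
$L^2(\h)$. Propositions \ref{l2} and \ref{parts} give
$M_k\subset L^2(\h)$ and
\begin{equation}\label{adj}
\la af,g\ra=\la f,a^\dagger g\ra,\qquad f,g\in M_k .
\end{equation}

Define $\rho(a)=\phi^{-1}(a^\dagger)$. This is a filtered antilinear
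automorphism of $U_k$, and the formulas in (a), (b), (c) show that
${\rm gr}\,\rho=\rho_0$. By Lemma \ref{bisp},
$\rho(a)\psi=a^\dagger\psi$. Put
$$
T(a)=\la a\psi,\psi\ra,\qquad (a,b)=\la a\psi,b\psi\ra .
$$
By Proposition \ref{props}(iii), the form $(a,b)$ is positive definite.
Holomorphic and antiholomorphic operators commute, so (\ref{adj}) gives
$$
T(a\rho(b))=\la b^\dagger a\psi,\psi\ra=(a,b)
$$
and
\begin{equation}\label{anti}
(\rho(a),\rho(b))=\la ba^\dagger\psi,\psi\ra
=\la a^\dagger b\psi,\psi\ra=(b,a).
\end{equation}
Thus $\rho^2$ is unitary. So is $\iota$, because $\psi$ is even. The
operator $\rho^2\iota$ is the identity on ${\rm gr}\,U_k$. Hence it is
both unitary and unipotent on each finite dimensional space $F_n$, and
so $\rho^2=\iota$. Finally, by (\ref{anti}),
$$
T(ab)=(a,\rho^{-1}(b))=(b,\rho(a))=T(b\,\iota(a)).
$$
If $\mu$ is purely imaginary, then $k$ is Hermitian, and $k\in\cP$ by
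Corollary \ref{region}. This completes the proof. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{star}]
This is Kontsevich's construction, see \cite{ES}. Identify $A_n$ with the
orthogonal complement of $F_{n-1}$ in $F_n$. It consists of the $a\in F_n$
with $T(aF_{n-1})=0$, or equivalently $T(F_{n-1}a)=0$. Then $T/T(1)$ is the
constant term, $\rho$ becomes $\rho_0$, and $\iota$ acts on $A_n$ by
$(-1)^n$. Let $a\in A_m$, $b\in A_n$ and $u\in A_l$. The number
$$
(ab,u)=T(a\,b\rho(u))=T(b\,\rho(u)\iota(a))
$$
vanishes if $n+l<m$ or $m+l<n$. This gives the formula for $a*b$.

Now let $k^*\in\Sigma k$. For $a$ homogeneous of degree $d$, put
$\sigma(a)=i^da^t$. This is an anti-automorphism of $U_k$ which acts on
$F_n/F_{n-1}$ by $i^n$. The trace $T$ vanishes in degrees $d\ne0$, since
$\psi$ is invariant under the circle. Also $T(a^t)=T(a)$ by Proposition
\ref{parts}, since $\psi$ is now real. Hence $\sigma$ preserves $T$, and
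so it preserves each $A_n$. The identity
$\sigma(a*b)=\sigma(b)*\sigma(a)$ gives the last statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cox}]
Let $N=rh/2$ be the number of reflections in $W$, and let $N'$ be their
number in a parabolic subgroup $W'$. The sum of the orthogonal projections
onto the root lines of $W$ is the scalar $h/2$. Therefore
$N'\le\frac h2\dim\h'$. Since $|\re z(E)|\le N'|\re c|$, the set $\cP$
contains the strip $|\re c|<1/h$. By Corollary \ref{region} it is convex
and stable under $c\mapsto-1-c$. So it contains the range in the
statement, and Theorem \ref{main} applies there.

By Proposition \ref{props}(i), it remains to show that $\psi\notin L^2$
for real $c\ge1/h$. For a regular unit vector $\theta$, put
$X(t)=t^{cN}\Phi(t\theta,\bar\theta)$ and $S(t)=\sum_wX_w(t)$. The matrix
$Z+cN$ is positive semidefinite, so (\ref{sys}) gives $|X|'\ge-|X|$. Hence
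$X$ is bounded as $t\to0$. Moreover,
$S'=-\sum_w\la w\bar\theta,\theta\ra X_w$. So $S(t)$ has a limit as
$t\to0$, locally uniformly in $\theta$.

If $\theta$ is real, then the kernel in (\ref{inteq}) is nonnegative, since
$-Z$ has nonnegative entries. Hence $X_w\ge0$ for all $w$ and $t$. Thus
$|S'|\le S$, and the limit is positive. It follows that
$|\psi(v)|\ge{\rm const}\cdot|v|^{-2cN}$ for small $v$ in a nonempty open
cone. This function is not square integrable, because $4cN\ge2r$.
\end{proof}

\section{Application: the Plancherel theorem for the complex
Calogero--Moser system}

For a real reflection group, the operators $L_q$ on $\h_\R$ are
diagonalized by the Dunkl transform \cite{Du,dJ}. We now diagonalize them
on $L^2(\h)^W$, for any complex reflection group. In rank one, transforms
of this kind are known as Hankel transforms over $\C$, see \cite{Qi}.

\begin{theorem}\label{planch}
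Let $k\in\cP$ be Hermitian.

(i) The space $U_k\psi_k$ is dense in $L^2(\h)^W$.

(ii) The formula $\cF_k(a\psi_k)=a^t\psi_{k^*}$, $a\in U_k$, defines a
unitary operator on $L^2(\h)^W$, with inverse $\cF_{k^*}$.

(iii) If $q\in\C[\h^*]^W$, and $f$ belongs to $U_k\psi_k$ or to
$C_c^\infty(\hr)^W$, then
$$
\cF_k(L_qf)(v)=q(\bar v)\,(\cF_kf)(v).
$$
\end{theorem}

Thus the operators $L_q$ on $C_c^\infty(\hr)^W$ have strongly commuting
normal extensions. Their joint spectrum is $\h^*/W$, and it is simple and
absolutely continuous.

The main point is completeness, which we prove in a slightly stronger form.

\begin{proposition}\label{dense}
Let $k\in\cP$. Let $g$ be a $W$-invariant function such that
$(1+|v|)^{-l}g\in L^2(\h)$ for some $l$. If $g$ is orthogonal to $M_k$,
then $g=0$.
\end{proposition}

\begin{proof}
First we show that
\begin{equation}\label{dil}
\int_\h p_1(v)\overline{p_2(v)}\,\psi(\lambda v)\,\overline{g(v)}\,dv=0
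\end{equation}
for all $p_1,p_2\in\C[\h]^W$ and $\lambda>0$. Put $R=1+|v|$, and let $d_i$
be the total degree of the symbol of $u_i$. By (\ref{glob}), the vector
with components $R^{-d_i}f_i(e^zv,\bar v)$ satisfies a linear differential
equation in $z$, whose coefficients are $O(R^2)$ for $|z|\le1$. So its
norm is at most $e^{C|z|R^2}$ times its norm at $z=0$. By Proposition
\ref{l2}, the function
$$
I(z)=\int_\h p_1\overline{p_2}\,K(e^zv,\bar v)\,\bar g\,dv
$$
is holomorphic near $z=0$. For real $z$ we have
$K(e^zv,\bar v)=\psi(e^{z/2}v)$. Rescaling $v$, we see in the same way
that $I$ is holomorphic near every real $z$. All its derivatives at $0$
vanish, because $p_1\overline{p_2}\,\eu^j\psi\in M_k$. This proves
(\ref{dil}).

Condition (\ref{dil}) is inherited by the dilates of $g$ and by its
Fourier components under the unit circle. So we may assume that
$g(\zeta v)=\zeta^mg(v)$ for $|\zeta|=1$. Let $W_0$ be the group of
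scalars in $W$. If $g\ne0$, then $|W_0|$ divides $m$.

Let $u\in\hr$ be a Lebesgue point of $g$ which is not an eigenvector of any
element of $W\setminus W_0$. Almost every point is of this kind. We will
show that $g(u)=0$. After a dilation, we may assume $|u|=1$. For large $n$
divisible by $|W_0|$, put
$$
P_n(v)=\sum_{w\in W}(v,wu)^n,\qquad
E_n(v)=P_{n+m}(v)\overline{P_n(v)}\,\psi(\sqrt n\,v).
$$
By (\ref{dil}), $\int E_n\bar g\,dv=0$.

The function $\ell(v)=|(v,u)|^2e^{-|v|^2}$ attains its maximum $e^{-1}$
exactly on the circle $\{\zeta u:|\zeta|=1\}$. The maximum is nondegenerate
in the normal directions. Let $Y\subset\hr$ be a thin tube around this
circle, whose translates under $W/W_0$ are disjoint. Then $\int_Y\ell^ndv$
has order of magnitude $e^{-n}n^{1/2-r}$.

For $\gamma<1$ close enough to $1$, the supremum of
$\max_w|(v,wu)|^2e^{-\gamma|v|^2}$ outside $WY$ is less than $e^{-1}$. By
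Proposition \ref{l2} and the Cauchy--Schwarz inequality, the integral of
$E_n\bar g$ outside $WY$ is therefore $O(e^{-(1+\varepsilon)n})$ for some
$\varepsilon>0$.

On $Y$, the terms of $P_n$ with $w\notin W_0$ are exponentially smaller
than the others. By Proposition \ref{sol}, we get
$$
E_n(v)=|W_0|^2\,(v,u)^m\,\ell(v)^n\,(1+o(1))
$$
uniformly on $Y$. The function $(v,u)^m\overline{g(v)}$ is invariant under
the circle, and $u$ is a Lebesgue point of it. Hence
$$
0=\lim_{n\to\infty}\frac{\int_\h E_n\bar g\,dv}{\int_Y\ell^ndv}
=|W|\,|W_0|\,\overline{g(u)} . \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{planch}]
Part (i) follows from Proposition \ref{dense}. The parameter $k^*$ is also
Hermitian and lies in $\cP$. We have
$a^t\psi_{k^*}=\overline{\rho(a)\psi_k}$. So, by (\ref{anti}), $\cF_k$ is
an isometry of $M_k$ onto $M_{k^*}$, and its inverse is $\cF_{k^*}$. This
gives (ii).

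Since $L_q^t$ is the operator $L_{q^-}$ for the parameter $k^*$, we have
$$
\cF_k(L_qa\psi_k)=a^tL_q^t\psi_{k^*}
=a^t\big(q(\bar v)\psi_{k^*}\big)=q(\bar v)\,\cF_k(a\psi_k).
$$
This proves (iii) on $M_k$. Thus the normal operator
$N_q=\cF_k^{-1}q(\bar v)\cF_k$ agrees with $L_q$ on $M_k$. By (\ref{adj}),
$N_q^*$ agrees with $L_q^\dagger$ there. By Proposition \ref{dense},
$M_{k^*}$ is dense in $L^2(\h,(1+|v|)^{2l}dv)^W$ for every $l$. Hence
$M_k$ is a core for $N_q^*$. For $g\in M_k$ and
$f\in C_c^\infty(\hr)^W$, ordinary integration by parts gives
$\la N_q^*g,f\ra=\la g,L_qf\ra$. Therefore $f$ lies in the domain of
$N_q$, and $N_qf=L_qf$.
\end{proof}

\end{document}
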